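\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{algo}[thm]{Algorithm}
\newcommand{\K}{\mathbf{K}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\rr}{\mathbf{r}}

\begin{document}
\title{Minor Sparsifiers via Determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given an undirected graph with $k$ terminals, a vertex cut sparsifier is a small graph on the same terminals in which any two sets of terminals are joined by the same number of vertex-disjoint paths as before. We show that there is always one of size $O(k^7\log^2k)$ that is a \emph{topological minor} of the given graph.

In a more general problem the paths must also visit prescribed terminals. We show that a topological minor of size $O(k^{13}\log^2k)$ preserves all instances of that problem at once.

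These appear to be the first polynomial bounds for minors. The first answers a question of Chekuri and Chuzhoy (2015), with no loss in the cut values, and implies that every graph of treewidth $w$ has a topological minor of size polynomial in $w$ and treewidth at least $(w-2)/3$. The proofs use sums of determinants in characteristic two (Bj\"orklund, 2010). The new observation is that these sums have so few zero patterns that a minor which solves a small sample of the instances solves most of them.
\end{abstract}

\section{Introduction}
Let $G$ be an undirected graph on $n$ vertices with a set $T$ of $k\ge2$ terminals. A vertex cut sparsifier replaces $G$ by a small graph with the same vertex connectivity between all sets of terminals. Sparsifiers of size polynomial in $k$ are known \cite{KW20}, but they are built by adding edges, so they need not inherit planarity, degree bounds or excluded minors from $G$. Whether a small sparsifier can be found \emph{inside} $G$ has been open.

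Call $H$ a \emph{topological $T$-minor} of $G$ if it arises from a subgraph containing $T$ by suppressing non-terminal vertices of degree two. An \emph{$A$--$B$ linkage} is a family of vertex-disjoint paths whose first vertices form $A$ and whose last vertices form $B$. The \emph{size} of a graph is its number of vertices plus edges. Combining the determinant sums of \cite{B10} with a sampling argument, we prove the following.

\begin{thm}\label{thm:cuts}
$G$ has a topological $T$-minor $H$ of size $O(k^7\log^2k)$ such that, for all $D\subseteq T$ and $A,B\subseteq T\setminus D$, the maximum number of vertex-disjoint $A$--$B$ paths is the same in $H-D$ as in $G-D$. It can be found deterministically in $2^{O(k)}n^{O(1)}$ time.
\end{thm}

\begin{thm}\label{thm:way}
$G$ has a topological $T$-minor $H$ of size $O(k^{13}\log^2k)$ such that, for all $D\subseteq T$ and $A,B,X\subseteq T\setminus D$, the graph $H-D$ has an $A$--$B$ linkage covering $X$ if and only if $G-D$ has one. It can be found by a Monte Carlo algorithm in $2^{O(k)}n^{O(1)}$ time.
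\end{thm}

Two further results come from the proof of Theorem~\ref{thm:cuts}.

\begin{thm}\label{thm:pairs}
Suppose a graph has an $A_i$--$B_i$ linkage of at most $k$ paths for $i=1,\dots,h$. Then it has a topological minor of size $O(h^2k^3)$ that retains all vertices of the sets $A_i,B_i$ and has such a linkage for every $i$. It can be found deterministically in polynomial time.
\end{thm}

\begin{cor}\label{cor:tw}
Every graph of treewidth $w\ge2$ has a topological minor of size $O(w^7\log^2w)$ and treewidth at least $(w-2)/3$.
\end{cor}

The size in Theorem~\ref{thm:cuts} cannot be $o(k^2)$. Take a square grid with $k/4$ pendant terminals along each side. In any minor, each of $k/4$ disjoint left--right paths meets each of $k/4$ disjoint top--bottom paths, by planarity. We leave open the best exponent, and whether the minors in Theorems~\ref{thm:cuts} and~\ref{thm:way} can be found in polynomial time.

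A sum of determinants is usually something to be evaluated. Here its value matters much less than the small number of variables it depends on.

\subsection{Previous Work}
Graphs that preserve all terminal cuts were introduced as mimicking networks by Hagerup et al.\ \cite{HKNR98}. With arbitrary edge capacities they may need exponential size \cite{KR13}. For unit vertex capacities, Kratsch and Wahlstr\"om \cite{KW20} obtain $O(k^3)$ vertices in randomized polynomial time. Their reduction removes a vertex and turns its neighborhood into a clique, so the result is in general not a minor.

The closest earlier work is by Chekuri and Chuzhoy \cite{CC15}. They prove the case $h=2$ of Theorem~\ref{thm:pairs} with the bound $O(k^4)$. They ask what size is needed for $h$ linkages, and suggest that a good bound would give topological minors that preserve vertex cuts within a polylogarithmic factor. Theorem~\ref{thm:pairs} gives a polynomial bound, and Theorem~\ref{thm:cuts} preserves the cuts exactly. They also show that a graph of treewidth $w$ has a topological minor of size $w^4\log^{O(1)}w$ and treewidth $w/\log^{O(1)}w$. That minor is smaller than ours, is subcubic, and is found in polynomial time. Corollary~\ref{cor:tw} reduces the loss in treewidth to a constant factor. For planar graphs, W{\l}odarczyk and Zehavi \cite{WZ23} preserve all linkages in a minor whose size is polynomial in $k$ and the treewidth. Table~\ref{tab} compares the bounds for general graphs.

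\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Source & Preserves & Vertices & Minor\\ \hline
\cite{KW20} & all vertex cuts & $O(k^3)$ & no\\ \hline
\cite{CC15} & two linkages & $O(k^4)$ & yes\\ \hline
here & $h$ linkages & $O(h^2k^3)$ & yes\\ \hline
here & all vertex cuts & $O(k^7\log^2k)$ & yes\\ \hline
here & all linkages through terminals & $O(k^{13}\log^2k)$ & yes\\ \hline
\end{tabular}
\caption{Exact sparsifiers for undirected graphs.}\label{tab}
\end{table}

Our algebraic tool comes from Bj\"orklund \cite{B10}, who placed Lov\'asz' determinant test for matchings \cite{L79} inside an inclusion--exclusion sum, so that non-solutions cancel in characteristic two. Cycles and linkages through specified vertices were later detected by related cancellations \cite{BHT12,FGKSS23}. Wahlstr\"om \cite{W13} wrote the cycle problem as a sum of determinants over orientations and compressed it by Gaussian elimination. Lemmas~\ref{lem:det} and~\ref{lem:sum} are his construction, adapted to several paths.

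On the combinatorial side, Lemmas~\ref{lem:color} and~\ref{lem:orbit} follow and sharpen the minimal minor and chain arguments of \cite{CC15}. Weighing deletion against contraction for two connectivities is familiar from matroid theory \cite{CW14}, and solving a small random sample of the constraints is in the spirit of Clarkson \cite{C95}.

\section{Our Approach}

\subsection{Preliminaries}
Disjoint always means vertex-disjoint, and a path may consist of one vertex. We work with graphs whose terminals can only be ends of paths.

\begin{definition}[Network]
A \emph{network} is a multigraph $N$ with a set $\Pi$ of vertices called \emph{ports}. The other vertices are \emph{inner}. An edge is \emph{inner} if both its ends are, and is a \emph{port edge} otherwise. A \emph{minor} of $N$ is obtained by deleting edges and contracting inner edges, in any order. The remaining edges keep their identity.
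\end{definition}

\begin{definition}[Query]
A \emph{query} $q=(A,B,M)$ consists of disjoint sets $A,B$ of equally many ports and a set $M$ of disjoint pairs of further ports. Its \emph{size} is the number of ports involved, and it is \emph{plain} if $M=\emptyset$.

A \emph{path system} for $q$ is a family of disjoint paths, called \emph{segments}, whose ends are exactly the ports of $q$ and whose other vertices are inner. Each segment has two distinct ends. The system is a \emph{solution} if adding the pairs in $M$ as edges turns it into an $A$--$B$ linkage, with no cycle left over. The paths of this linkage are its \emph{routes}.
\end{definition}

A query solvable in a minor of $N$ is solvable in $N$, because a solution passes each contracted vertex at most once. We call $N$ \emph{minimal} for a set $S$ of queries if all of $S$ is solvable in $N$, but deleting any edge or contracting any inner edge makes some member of $S$ unsolvable. A network that solves $S$ has a minor that is minimal for $S$.

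\begin{lem}\label{lem:sub}
If a minor $N'$ of $N$ has $m$ edges, then $N$ has a subgraph that solves every query solvable in $N'$, and in which the ports and the vertices of degree at least three have total degree $O(m)$.
\end{lem}
\begin{proof}
Keep the $m$ edges of $N'$. Every inner vertex of $N'$ stands for a connected set in $N$. In each such set keep a minimal tree of contracted edges that joins the ends of the kept edges. Solutions lift through these trees. If $j$ edge ends are attached to a tree, then its vertices of degree at least three have total degree at most $3j$.
\end{proof}

To \emph{clean} a graph with terminals, repeatedly remove loops, duplicate edges and non-terminals of degree at most one, and suppress non-terminals of degree two. This gives a topological $T$-minor and does not affect which linkages through terminals exist. No degree increases. So if the terminals and the vertices of degree at least three have total degree $O(m)$, the cleaned graph has size $O(m+|T|)$.

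\subsection{Determinants}
Give each edge $e$ of $N$ a variable $x_e$, and let $\mathbb F$ be the field of rational functions in these variables over GF$(2)$. Define a symmetric matrix $\K$ indexed by the vertices. For $u\ne v$, the entry $\K_{u,v}$ is the sum of the variables of the edges joining $u$ and $v$. The diagonal is $1$ at inner vertices and $0$ at ports.

Let $U$ be the set of inner vertices and $\LL=\K[U,U]$. Every principal minor of $\LL$ has constant term $1$. Hence $\LL$ is invertible, and we can form the symmetric matrix
\begin{equation}\label{eq:W}
\W=\K[\Pi,\Pi]+\K[\Pi,U]\,\LL^{-1}\,\K[U,\Pi].
\end{equation}
For a path system $P$, let $x^P$ be the product of its edge variables, and let $\LL-P$ be $\LL$ without the rows and columns of the vertices on $P$.

\begin{lem}\label{lem:det}
For a plain query $(A,B,\emptyset)$,
\[
\det\LL\cdot\det\W[A,B]=\sum_P x^P\det(\LL-P),
\]
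where $P$ ranges over its solutions.
\end{lem}
\begin{proof}
By Schur's formula the left side is $\det\K[U\cup A,U\cup B]$, and there are no signs in characteristic two. A term of this determinant is a bijection from $U\cup A$ to $U\cup B$, with an edge chosen for each vertex that is moved. Following the bijection from $A$ traces out a solution $P$. What remains is an arbitrary term of $\det(\LL-P)$.
\end{proof}

\subsection{Inclusion--Exclusion for Routes}
Let $q=(A,B,M)$, and order each pair in $M$ arbitrarily. For $Y\subseteq M$, let $A_Y$ consist of $A$, the first ports of the pairs in $Y$, and the second ports of the other pairs. Let $B_Y$ be the remaining ports of $q$. Define
\begin{equation}\label{eq:phi}
\Phi_q(\W)=\sum_{Y\subseteq M}\det\W[A_Y,B_Y].
\end{equation}
If $q$ has size at most $p$, this is a polynomial of degree at most $p/2$ in the entries $\W_{s,t}=\W_{t,s}$ for distinct ports $s,t$ of $q$. The polynomial does not depend on the network.

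\begin{lem}\label{lem:sum}
For every query $q$,
\begin{equation}\label{eq:sum}
\det\LL\cdot\Phi_q(\W)=\sum_Px^P\det(\LL-P),
\end{equation}
where $P$ ranges over the solutions of $q$. Moreover, $q$ is solvable if and only if $\Phi_q(\W)\ne0$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:det}, a path system $P$ is counted once for each $Y$ such that every segment has one end in $A_Y$ and one in $B_Y$. The graph $P+M$ consists of cycles and of paths with ends in $A\cup B$. Along each of them the ports must alternate between $A_Y$ and $B_Y$. A path allows one such assignment if it joins $A$ to $B$, and none otherwise. A cycle allows two. So solutions are counted once, and all other path systems an even number of times.

For the last claim, take a solution $P$ with the fewest edges. Each $\det(\LL-P')$ has constant term $1$, so the monomial $x^P$ occurs exactly once in (\ref{eq:sum}).
\end{proof}

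\subsection{Moving from Two Queries to All}
Let $c(p)$ be the largest number of edges in a network that is minimal for two queries of size at most $p$. We bound it in the next two sections. Everything in this subsection also holds with all queries plain, in which case we write $c_0(p)$.

Let $N$ be minimal for a set $S$. For each edge $e$, fix a query $q_e\in S$ that is unsolvable after deleting $e$, and a query $q'_e\in S$ that is unsolvable after contracting $e$. For a port edge put $q'_e=q_e$. Then
\begin{equation}\label{eq:keep}
\text{every minor of $N$ that solves both $q_e$ and $q'_e$ contains $e$,}
\end{equation}
since such a minor can neither delete nor contract $e$.

\begin{lem}\label{lem:h}
A network that is minimal for $h$ queries of size at most $p$ has at most $h^2c(p)$ edges.
\end{lem}
\begin{proof}
For each pair of the queries choose a minor that is minimal for that pair. By (\ref{eq:keep}), every edge belongs to one of these minors.
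\end{proof}

There are exponentially many queries, so this is not enough. The determinants let us replace $h$ by a polynomial, with the help of two known results.

\begin{lem}[R\'onyai, Babai and Ganapathy \cite{RBG01}]\label{lem:rbg}
Over any field, $m$ polynomials of degree at most $\delta$ in $d$ variables have at most $\binom{m\delta+d}{d}$ zero patterns. A zero pattern is the set of those polynomials that vanish at a given point.
\end{lem}

\begin{lem}[$\epsilon$-nets \cite{HW87,BEHW89}]\label{lem:net}
Given a set system of VC-dimension at most $\Delta$, where $\Delta\geq 1$, and a probability distribution on its finite ground set, there are $O(\Delta)$ elements that meet every set of measure at least $1/4$.
\end{lem}

\begin{cor}\label{cor:all}
A network with $p\ge2$ ports that is minimal for some set of queries has $O(c(p)\,p^4\log^2p)$ edges.
\end{cor}
\begin{proof}
Let $N$ have $m>0$ edges, and list the $2m$ queries $q_e,q'_e$, with repetitions. For each minor of $N$, consider its \emph{failure set}: the entries of the list that it does not solve.

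The matrix $\W$ of a minor has its entries in $\mathbb F$. By Lemma~\ref{lem:sum}, each failure set is therefore a zero pattern of the polynomials $\Phi_q$, in $d=\binom p2$ variables. If the failure sets shatter $td$ entries, then Lemma~\ref{lem:rbg} gives
\[
2^{td}\le\binom{tdp+d}{d}\le\bigl(3(tp+1)\bigr)^d,
\]
so $t=O(\log p)$. Thus the VC-dimension is $O(p^2\log p)$.

Apply Lemma~\ref{lem:net} to the uniform distribution on the list. It gives a set $S'$ of $O(p^2\log p)$ queries such that a minor solving $S'$ fails on fewer than $m/2$ entries. Let $N'$ be a minor of $N$ that is minimal for $S'$. For more than $m/2$ edges $e$, it solves both $q_e$ and $q'_e$. By (\ref{eq:keep}) it contains all these edges. Lemma~\ref{lem:h} now gives $m/2<|S'|^2c(p)$.
\end{proof}

\section{Vertex Cuts}\label{sec:cuts}
We start with the easier application, which needs only plain queries. The two lemmas below are stated for general queries, since we use them again in Section~\ref{sec:way}.

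Let $N$ be minimal for two queries $q,q'$ of size at most $p$. Fix a \emph{blue} solution of $q$ and a \emph{red} solution of $q'$, and orient all segments along their routes.

\begin{lem}\label{lem:color}
Every edge has a color. Every inner edge has exactly one color, and both its ends lie on both solutions. Every solution of $q$ has exactly the blue inner edges as its inner edges, and likewise for $q'$ and red.
\end{lem}
\begin{proof}
An uncolored edge could be deleted. An inner edge with both colors could be contracted. So could an inner edge of one color that has an end outside the other solution. These facts hold for any pair of solutions. Hence the inner edges of any solution of $q$ are precisely those that are not red, and symmetrically for $q'$.
\end{proof}

Let $I$ be the graph formed by the inner edges and their ends. Each vertex of $I$ has two blue and two red edges in $N$, where a port edge may have both colors. So $I$ has maximum degree at most four. There are at most $2p$ port edges, and we call their ends in $I$ \emph{boundary} vertices.

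A set $Z\subseteq V(I)$ is \emph{separating} if it contains the boundary vertices, and every component of $I-Z$ meets at most one segment of each blue route and at most one segment of each red route.

\begin{lem}\label{lem:orbit}
If $Z$ is separating, then $I-Z$ has at most $2p|Z|^2$ vertices. Hence $N$ has $O(p+p|Z|^2)$ edges.
\end{lem}
\begin{proof}
Fix a component $C$ of $I-Z$, and let $\Sigma$ be the set of blue segments that meet it. The \emph{blue exchange digraph} of $C$ has the edges of these segments as its nodes. It has an arc from the edge entering $v$ to the edge leaving $v'$ whenever $v=v'$ or $vv'$ is a red edge of $C$.

We claim that this digraph is acyclic. Suppose it has a cycle. The nodes of the cycle are inner edges, because a port edge has no incoming arc or no outgoing arc. Remove these blue edges. For each arc of the cycle that comes from a red edge $vv'$, insert that edge, directed from $v'$ to $v$. Every inner vertex on $\Sigma$ then has equal in-degree and out-degree, at most one. So we obtain disjoint paths from the initial ports of $\Sigma$ to its final ports, in some order.

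Substitute these paths for $\Sigma$. The segments in $\Sigma$ lie on different routes. Each new path therefore joins the beginning of one old route to the end of an old route, and no cycle is formed. We have a solution of $q$ that misses a blue inner edge, contrary to Lemma~\ref{lem:color}. This proves the claim. The red exchange digraph is defined in the same way and is also acyclic.

Let $\sigma(v)$ and $\tau(v)$ be the blue and the red successor of $v$. Define partial maps on $I-Z$ by
\[
f(v)=\sigma(\tau(v)),\qquad g(v)=\sigma^{-1}(\tau(v)),
\]
each defined when $\tau(v)$ and the image both lie in $I-Z$. The maps are injective and stay within a component. Each is undefined at no more than $2|Z|$ vertices. Whenever the image is defined, the exchange digraphs contain the following arcs:
\begin{enumerate}
\item from the red edge leaving $v$ to the red edge leaving $f(v)$, and to the red edge leaving $g(v)$;
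\item from the blue edge entering $v$ to the blue edge entering $f(v)$;
\item from the blue edge leaving $g(v)$ to the blue edge leaving $v$.
\end{enumerate}
By (1) the orbits of $f$ and $g$ are paths, so each map has at most $2|Z|$ orbits.

Suppose distinct vertices $v,w$ share an $f$-orbit, a $g$-orbit and a blue segment. By (1) they appear in the same order in both orbits, say $v$ before $w$. By (2) and acyclicity, $v$ precedes $w$ on the blue segment. By (3) and acyclicity, $w$ precedes $v$ on it. This is impossible. There are at most $p/2$ blue segments, so $I-Z$ has at most $(2|Z|)^2p/2$ vertices.
\end{proof}

For plain queries every route is a single segment, so the boundary vertices form a separating set. Thus
\begin{equation}\label{eq:c0}
c_0(p)=O(p^3).
\end{equation}

\subsection{The Algorithm}
We can now prove Theorem~\ref{thm:cuts}. Turn $G$ into a network $N$ by replacing each terminal $t$ with two ports $t^-$ and $t^+$. Each edge of $G$ is replaced by all edges between the copies of its ends. For a set $Y$ of terminals, $Y^-$ and $Y^+$ denote the corresponding sets of ports.

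\begin{algo}\label{algo}
Given a set $S$ of queries solvable in $N$:
\begin{enumerate}
\item As long as some deletion or contraction keeps all of $S$ solvable, perform it.
\item Take the subgraph of $N$ that Lemma~\ref{lem:sub} gives for the resulting minor.
\item Identify $t^-$ with $t^+$ for every terminal $t$, giving a subgraph of $G$, and clean it. Return the result $H$.
\end{enumerate}
\end{algo}

Let $S$ consist of all solvable plain queries. There are at most $3^{2k}$ of them, and each is tested by a maximum flow computation. By Corollary~\ref{cor:all} and (\ref{eq:c0}), $H$ has size $O(k^7\log^2k)$.

Paths in $H-D$ lift to $G-D$. Conversely, take disjoint $A$--$B$ paths in $G-D$, and set aside those with a single vertex. Let $A_0$, $B_0$ and $Y$ be the first vertices, the last vertices and the interior terminals of the others. Cutting them at $Y$ solves the query $(A_0^+\cup Y^+,B_0^-\cup Y^-,\emptyset)$, so the subgraph in step 2 solves it too.

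After step 3 identifies the ports, such a solution becomes a directed graph with all in-degrees and out-degrees at most one. Its sources are $A_0$, its sinks are $B_0$, and it uses no terminal outside $A_0\cup B_0\cup Y$. It contains an $A_0$--$B_0$ linkage. Adding back the single-vertex paths completes the proof. \qed

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Let all vertices of the graph be inner. For each $i$, attach a new pendant port to each vertex of $A_i$ and another to each vertex of $B_i$. The linkages become $h$ plain queries of size at most $2k$. Run steps 1 and 2 of Algorithm~\ref{algo}, drop the ports, and clean with the vertices of the sets $A_i,B_i$ as terminals. The size bound follows from Lemma~\ref{lem:h} and (\ref{eq:c0}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tw}]
A graph of treewidth $w$ has a set $T$ of $k=w+1$ vertices with an $A$--$B$ linkage for all $A,B\subseteq T$ of equal size. A minimum hitting set of a bramble of order $w+1$ is such a set \cite{ST93,R97}. The minor $H$ from Theorem~\ref{thm:cuts} has the same linkages.

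Let $H$ have treewidth $t$. Then it has a separation $(V_1,V_2)$ with $|V_1\cap V_2|\le t+1$ in which $V_1\setminus V_2$ and $V_2\setminus V_1$ each contain at most $2k/3$ terminals \cite{RS86}. Choose $A\subseteq T\cap V_1$ and $B\subseteq T\cap V_2$ of size $\lceil k/3\rceil$. Every path of an $A$--$B$ linkage meets $V_1\cap V_2$, so $t+1\ge k/3$.
\end{proof}

\section{Linkages Through Terminals}\label{sec:way}
For general queries we have to find a small separating set, that is, to keep the segments of each route apart. Three difficulties arise.
\begin{itemize}
\item First, two segments may be connected by paths that cross many other segments. Rerouting along them can detach a cycle containing a pair of $M$.
\item Second, many connections between two segments need not allow any rerouting. It depends on the order in which they are attached.
\item Third, two segments of one route can form the sides of a long ladder while that solution remains unique.
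\end{itemize}
For the first difficulty we differentiate the sum (\ref{eq:phi}). For the second we look at three segments at a time. For the third we use the other solution.

Put $\kappa=p+3$. The next lemma is a closure property in the manner of Bondy and Chv\'atal \cite{BC76}.

\begin{lem}\label{lem:closure}
Let $q$ be a query of size at most $p$ in any network $N$. Let $u,w$ be distinct inner vertices that are adjacent, or are joined by $\kappa$ internally disjoint paths of inner edges. If $q$ is solvable after adding a new edge $uw$, then it is solvable in $N$.
\end{lem}
\begin{proof}
We may assume that $u$ and $w$ are not adjacent. Suppose $q$ is not solvable in $N$, so that $F=\Phi_q(\W)$ is the zero function.

Let $\Gamma=\LL^{-1}$. For an inner vertex $v$, let $\rr(v)$ be row $v$ of $\Gamma\,\K[U,\Pi]$, restricted to the ports of $q$. For an inner edge $e=yz$, differentiation gives
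\[
\partial_e\rr(v)=\Gamma_{v,y}\rr(z)+\Gamma_{v,z}\rr(y),\qquad
\partial_e\W_{s,t}=\rr(y)_s\rr(z)_t+\rr(y)_t\rr(z)_s .
\]
By the chain rule, $\partial_eF=\varphi(\rr(y),\rr(z))$, where $\varphi$ is the symmetric bilinear form
\[
\varphi(\alpha,\beta)=\sum_{s<t}\frac{\partial\Phi_q}{\partial\W_{s,t}}(\W)\,(\alpha_s\beta_t+\alpha_t\beta_s).
\]

We first show that $\varphi(\rr(u),\rr(w))\ne0$. It is the derivative, at $x_{uw}=0$, of the function $F$ of the enlarged network. All solutions in that network use the new edge. So the right side of (\ref{eq:sum}) is $x_{uw}$ times a polynomial that does not involve $x_{uw}$. This polynomial is nonzero by Lemma~\ref{lem:sum}, and the derivative equals it divided by $\det\LL$.

Let the $i$th of the $\kappa$ paths begin with the edge $uu_i$ and end with the edge $w_iw$. Differentiate the identity $\varphi(\rr(u),\rr(u_i))=0$ with respect to the variable of $w_jw$. This gives
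\begin{align*}
\Gamma_{u_i,w_j}\,\varphi(\rr(u),\rr(w))={}&\psi(\rr(u_i),\rr(w_j))+\Gamma_{u,w}\,\varphi(\rr(w_j),\rr(u_i))\\
&+\Gamma_{u,w_j}\,\varphi(\rr(w),\rr(u_i))+\Gamma_{u_i,w}\,\varphi(\rr(u),\rr(w_j)).
\end{align*}
Here $\psi$ collects the derivatives of the coefficients of $\varphi$. By the chain rule again, it is a bilinear form that does not depend on $i$ and $j$.

View both sides as matrices indexed by $i$ and $j$. The first two terms on the right together have rank at most $p$, and the last two have rank at most one each. Hence $(\Gamma_{u_i,w_j})$ has rank at most $p+2$.

Now set all variables to zero except those on the disjoint subpaths from $u_i$ to $w_i$. Then $\LL$ stays invertible, and $(\Gamma_{u_i,w_j})$ becomes diagonal with nonzero diagonal entries. So its rank is $\kappa=p+3$, a contradiction.
\end{proof}

We return to the setting of Section~\ref{sec:cuts}, where $N$ is minimal for $q$ and $q'$. The next two lemmas are stated for blue and hold for red by symmetry.

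\begin{lem}\label{lem:triple}
Let $a,b,c$ be distinct blue segments, at least two of them on the same route. Then $I$ does not contain $18\kappa$ disjoint paths that each meet all three.
\end{lem}
\begin{proof}
Suppose it does. On each $y\in\{a,b,c\}$ choose an inner edge $e_y$ such that exactly half of the paths meet $y$ before $e_y$. Let $S_y$ be the set of these paths, and $\overline{S_y}$ the set of the others. Let $y^1$ and $y^2$ be the sets of inner vertices of $y$ before and after $e_y$.

A path \emph{straddles} $y$ if it meets both $y^1$ and $y^2$. At most $\kappa$ paths do so. Otherwise $\kappa$ of them avoid $e_y$. Contract $y^1$ and $y^2$ to two vertices and delete $e_y$. An edge between these two vertices would make $q$ solvable, and Lemma~\ref{lem:closure} shows that the edge is not needed. Then $N$ has a solution avoiding $e_y$, contrary to Lemma~\ref{lem:color}.

Next take two of the segments, $y$ and $z$. Let $N^\circ$ be obtained by contracting each of $y^1,y^2,z^1,z^2$ to a vertex and deleting $e_y$ and $e_z$. By Lemma~\ref{lem:color}, $q$ is not solvable in $N^\circ$.

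Suppose $y$ and $z$ lie on different routes. Adding the edges $y^1z^2$ and $z^1y^2$ to $N^\circ$ makes $q$ solvable, since the two routes can swap their ends. The sets $S_y\setminus S_z$ and $S_z\setminus S_y$ have the same size. If this size were at least $3\kappa$, each set would contain $\kappa$ paths that straddle neither segment. These give $\kappa$ connections from $y^1$ to $z^2$, and $\kappa$ from $z^1$ to $y^2$, with disjoint interiors outside $y\cup z$. Two applications of Lemma~\ref{lem:closure} would remove both added edges. Therefore
\[
|S_y\,\triangle\,S_z|<6\kappa .
\]

Suppose instead that $y$ and $z$ lie on the same route. Now adding $y^1z^1$ and $y^2z^2$ makes $q$ solvable, since the part of the route between $e_y$ and $e_z$ can be traversed backwards. The same argument, applied to the equally large sets $S_y\cap S_z$ and $\overline{S_y}\cap\overline{S_z}$, gives
\[
|S_y\,\triangle\,\overline{S_z}|<6\kappa .
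\]

The second case occurs for one or for all three of the pairs among $a,b,c$. Going once around the three pairs thus complements an odd number of times. The triangle inequality gives $18\kappa=|S_a\,\triangle\,\overline{S_a}|<18\kappa$, a contradiction.
\end{proof}

\begin{lem}\label{lem:menger}
Two distinct segments $a,b$ of one blue route are joined by only $O(p^2)$ disjoint paths in $I$.
\end{lem}
\begin{proof}
We may assume that the paths have their interiors outside $a\cup b$. A path with an interior vertex meets a third blue segment. There are $O(p^2)$ such paths by Lemma~\ref{lem:triple}. It remains to count the edges between $a$ and $b$, which are all red.

We use two consequences of Lemma~\ref{lem:color}.
\begin{enumerate}
\item[(i)] No red edge joins two inner vertices of one blue segment, since it would give a shortcut.
\item[(ii)] Two disjoint red edges between $a$ and $b$ appear in opposite orders on $a$ and on $b$. Otherwise the route could use both and traverse its part between them backwards.
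\end{enumerate}

Choose a maximal family of disjoint paths in $I$ with at most three edges, each meeting $a$, $b$ and a third blue segment. Let $R$ consist of their vertices and the boundary vertices. By Lemma~\ref{lem:triple}, $|R|=O(p^2)$. Since $I$ has maximum degree at most four, it suffices to show that every vertex $v$ of $b$ with a neighbor $u$ on $a$ in $I$ is within distance three of $R$.

Suppose $v$ is not. Its other red edge $vw$ is then inner. By (i), $w$ is not on $b$. The path $uvw$ avoids $R$, so maximality puts $w$ on $a$. Name $u$ and $w$ so that $u$ comes first on $a$, and let $z$ be the blue successor of $u$.

If $z=w$, the red solution can replace $uvw$ by the blue edge $uw$, contrary to Lemma~\ref{lem:color}. So $z$ lies strictly between $u$ and $w$. It is not a boundary vertex, so it has a red inner edge $zy$. We have $y\ne v$, because the red neighbors of $v$ are $u$ and $w$. By (i), $y$ is not on $a$. The path $vuzy$ avoids $R$, so $y$ is on $b$.

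Now (ii) for $uv$ and $zy$ says that $y$ precedes $v$ on $b$. For $zy$ and $wv$ it says that $v$ precedes $y$. This contradiction proves the lemma.
\end{proof}

\subsection{The Algorithm}
To prove Theorem~\ref{thm:way}, run Algorithm~\ref{algo} on the same network as before. Let $S$ consist of the solvable queries of the form
\begin{equation}\label{eq:query}
\bigl(A_0^+,\;B_0^-,\;\{y^-y^+:y\in Y\}\bigr),
\end{equation}
where $A_0,B_0,Y$ are disjoint sets of terminals. There are at most $4^k$ of them.

Take an $A$--$B$ linkage in $G-D$ that covers $X$, and set aside its single-vertex paths. Let $A_0$, $B_0$ and $Y$ be the first vertices, last vertices and interior terminals of the other paths. Then (\ref{eq:query}) is in $S$. Any solution of it becomes, in step 3, an $A_0$--$B_0$ linkage whose terminals are exactly $A_0\cup B_0\cup Y$. Adding back the single-vertex paths gives the required linkage in $H-D$. In the other direction, linkages lift from $H-D$ to $G-D$.

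We test solvability as in \cite{B10}. The left side of (\ref{eq:sum}) equals
\[
\sum_{Y\subseteq M}\det\K[U\cup A_Y,\,U\cup B_Y],
\]
a polynomial of degree $O(n)$ given by at most $2^k$ determinants. Evaluate it at a random point of GF$(2^\ell)$. By the Schwartz--Zippel lemma, a nonzero polynomial vanishes there with probability $O(n)/2^\ell$. The algorithm makes $4^kn^{O(1)}$ tests. With $\ell$ a sufficiently large multiple of $n$, all of them are correct except with probability $2^{-n}$. The running time is $2^{O(k)}n^{O(1)}$.

\subsection{Size Analysis}
Consider a network that is minimal for two queries of size at most $p$. By Lemma~\ref{lem:menger} and Menger's theorem, any two segments of one route can be separated in $I$ by $O(p^2)$ vertices. There are $O(p^2)$ such pairs in the two colors. The union of these separators and the boundary vertices is a separating set of size $O(p^4)$. Lemma~\ref{lem:orbit} then gives
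\[
c(p)=O(p^9).
\]
By Corollary~\ref{cor:all} with $p=2k$, step 1 of Algorithm~\ref{algo} ends with $O(k^{13}\log^2k)$ edges. By Lemma~\ref{lem:sub}, the same bound holds for the size of $H$. This proves Theorem~\ref{thm:way}. \qed

\end{document}
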